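\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Explicit Counterexamples to the Finite Dimensional Basis Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\varepsilon>0$. For every large $n$ we write down a centrally symmetric polytope in $\R^n$, with at most $n^{C(\varepsilon)}$ vertices, such that in the corresponding normed space every projection of rank $j$ has norm at least $c(\varepsilon)n^{-2/3-\varepsilon}\min\{j,n-j\}$. In particular, every basis of this space has basis constant at least $c(\varepsilon)n^{1/3-\varepsilon}$. The construction is given by a closed formula and uses neither randomness nor search.
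\end{abstract}

\section{Introduction}

The finite dimensional basis problem asks whether every finite dimensional normed space has a basis whose partial sum projections are bounded by a universal constant. Write $\mathrm{bc}(X)$ for the best bound that a basis of $X$ can achieve. The problem was solved in the negative by Gluskin \cite{Gl} and Szarek \cite{Sz83}. In Szarek's sharp form, the theorem states that for every even $n$ there is a real normed space $X$ of dimension $n$ on which every projection $P$ of rank $n/2$ satisfies
\begin{equation}\label{random}
\|P\|\geq c\sqrt n .
\end{equation}
Here $c>0$ is universal. Thus $\mathrm{bc}(X)\ge c\sqrt n$, which is the largest possible order by John's theorem. Geometrically, the unit ball of $X$ is far from every product of two bodies of half the dimension. Behind (\ref{random}) lies the fact that a space can have very few well bounded operators other than the multiples of the identity. This also leads to real spaces that are far from every complex space \cite{Sz86}. See \cite{MT} for a survey.

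These proofs are probabilistic. The unit ball is the absolutely convex hull of random points, and one takes a union bound over a net in the $n^2$-dimensional space of operators. The problem of replacing such constructions by explicit ones is discussed in Section 4 of \cite{SzICM}. Exhaustive search over the random model takes time exponential in a power of $n$.

The explicit results that we know of are of a much smaller order. Spaces with no nontrivial projection of norm one go back to Bohnenblust \cite{Bo}. Kobos \cite{Ko15} gave spaces in which all hyperplane projections have norm at least $1+\exp(-Cn^2\log n)$, and recently showed that a lower bound $c>1$ can hold in every dimension $n\ge3$ \cite{Ko26}. Epperlein \cite{Ep} certified the bound $1.01$ for a three dimensional polytope. We are not aware of any explicit sequence of finite dimensional spaces for which $\mathrm{bc}(X)$ has been shown to be unbounded.

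A related construction is Fresen's explicit version of Dvoretzky's theorem for permutation invariant norms \cite{Fr}. He replaces the rows of a Gaussian matrix by a finite cloud of points, all of whose one dimensional marginals are close to Gaussian. A permutation invariant norm sees only these marginals, so the cloud works in every direction at once. Similarly, we use clouds whose marginals obey a Gaussian bound in every direction to handle every operator at once, which removes the net. We need only finitely many moments of the marginals, so our clouds have polynomial size. The new difficulty is that the clouds now serve as the vertices of the unit ball, and we must show that no operator carries one cloud close to another.

The purpose of this paper is to construct explicit spaces with $\mathrm{bc}(X)\ge n^{1/3-o(1)}$. Theorem \ref{main} says more: the well bounded operators on these spaces are all close to multiples of the identity. The exponent $1/3$ falls short of the exponent $1/2$ in (\ref{random}), and we do not know how to reach $1/2$ explicitly.

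\section{Main result}\label{sec:result}

Fix integers $r\ge2$ and $n\ge18$. Let $k$ be the largest odd integer with $6k\le n$, let $p$ be the least power of $2$ with $p^r\ge k$, and put $m=p^r$. Then
\[
k\le m\le 2^rk,\qquad 6k\le n\le 6k+11 .
\]
Let $\F\subset\K$ be the fields with $p$ and $m$ elements, let $\Tr:\K\to\F$ be the trace, and let $\psi:\F\to\{-1,1\}$ be a nontrivial additive character. Fix a basis of $\K$ over $\F$ and write $\xi_1,\dots,\xi_r\in\F$ for the coordinates of $\xi\in\K$. We index the coordinates of $\R^m$ by $\K$, in a fixed order, and let $R:\R^m\to\R^k$ keep the first $k$ of them.

For positive even integers $q$ and $d$, the \emph{cloud} $\cC(q,d)$ is the family of unit vectors $x\in\R^m$ given by
\begin{equation}\label{cloud}
x(\xi)=m^{-1/2}\,\psi\big(f_1(\xi_1)+\dots+f_r(\xi_r)+\Tr g(\xi)\big).
\end{equation}
Here each $f_j$ ranges over the polynomials of degree less than $q$ over $\F$, and $g$ ranges over the polynomials
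\[
g(\xi)=\sum_{s=1}^{d}\gamma_s\xi^{q+2s-1},\qquad \gamma_s\in\K .
\]
Members are counted with multiplicity, so there are $m^{q+d}$ of them.

Index the standard basis of $\R^k$ by the residues $s=0,\dots,k-1$ modulo $k$, and define orthogonal matrices by
\[
U_1e_s=e_{s+1},\qquad U_2e_s=e_{2s},\qquad
U_3e_s=\left\{\begin{array}{rcl} e_s&:&s<k/2\\ -e_s&:&s>k/2.\end{array}\right.
\]
Write $\R^n=(\R^k)^6\oplus\R^{n-6k}$ and let $I_1,\dots,I_6:\R^k\to\R^n$ be the inclusions of the first six summands. The following table defines, for $1\le i\le14$, an isometry $J_i:\R^k\to\R^n$, a \emph{class} $\kappa_i$ and a \emph{level} $l_i$.
\[
\begin{array}{c|c|c|c}
i&J_i&\kappa_i&l_i\\ \hline
1,\dots,6&I_i&0&i\\
7,\dots,12&I_{13-i}&1&i\\
13&(I_1+I_3+I_4+I_5+I_6)/\sqrt5&2&13\\
14&(I_2+I_3+I_4U_1+I_5U_2+I_6U_3)/\sqrt5&2&13
\end{array}
\]
Set $q_0=8r^4$, $q_1=4r^2$, $q_2=2$ and $d_l=(2r)^lq_0$, and put
\[
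\cC_i=\cC(q_{\kappa_i},d_{l_i}),\qquad \rho_i=m^{-\kappa_i/12}.
\]
Let $X_{n,r}$ be the space $\R^n$ whose unit ball is the absolutely convex hull of the standard basis vectors and the points
\begin{equation}\label{vertices}
\rho_iJ_iRx,\qquad x\in\cC_i,\quad 1\le i\le14 .
\end{equation}
This polytope has at most $2n+28m^{2d_{13}}\le(2^rn)^{Cr^{17}}$ vertices. For fixed $r$ the points (\ref{vertices}) can be listed in time polynomial in $n$.

We write $\|T\|$ for the norm of $T$ as an operator on $X_{n,r}$, and $\|T\|_{S_1}$ for the sum of its singular values.

\begin{theorem}\label{main}
There is a universal constant $C$ such that the following holds for all $r\ge2$ and $n\ge18$. For every linear map $T$ on $X_{n,r}$ there exists $t\in\R$ with
\[
\|T-tI\|_{S_1}\le r^{Cr}\,n^{2/3+2/r}\,\|T\| .
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $\lambda=r^{-Cr}n^{1/3-2/r}$.
\begin{enumerate}
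\item[(i)] Every projection $P$ of rank $j$ on $X_{n,r}$ has $\|P\|\ge\lambda\min\{j,n-j\}/n$.
\item[(ii)] $\mathrm{bc}(X_{n,r})\ge\lambda/3$.
\item[(iii)] Every operator $S$ on $X_{n,r}$ with $S^2=-I$ has $\|S\|\ge\lambda$.
\end{enumerate}
\end{corollary}

Any fixed $r\ge2/\varepsilon$ gives the statement in the abstract. Taking $r$ of order $(\log n/\log\log n)^{1/2}$ gives
\[
\mathrm{bc}(X_{n,r})\ge n^{1/3}\exp\big(-C\sqrt{\log n\log\log n}\big)
\]
with quasi-polynomially many vertices.

Here is an outline of the proof. Associate with the index $i$ the subspace
\begin{equation}\label{Ei}
E_i=\operatorname{span}\{J_j\R^k:\ \kappa_j=\kappa_i,\ l_j\ge l_i\}.
\end{equation}
Classes $0$ and $1$ give two opposite flags of coordinate subspaces, and class $2$ gives one further subspace. An operator on $(\R^k)^6$ that preserves all of them is block diagonal, its blocks are equal, and they commute with $U_1,U_2,U_3$. It is therefore scalar. So we aim to show that a well bounded $T$ nearly maps $J_i\R^k$ into $E_i$.

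To do this we apply $T$ to a typical point of the $i$th cloud and test the result against a functional that vanishes on $E_i$. The functional must be small on all the other clouds. For clouds of lower level, a union bound shows that it has size about $m^{-1/2}$. This is an explicit form of the basic step in Gluskin's method. Clouds of higher class are far too large for a union bound. However, only a short list of their points can correlate with a given vector, and the $i$th cloud is a union of tensor products, whose factors we can expose one at a time. This gives about $m^{-1/4}$. The weights $\rho_i$ balance the two estimates at $m^{-1/3}$.

Several ingredients are classical. Polynomial constructions of signs with limited independence are standard \cite{ABI}, and the list bound is Johnson's argument from coding theory \cite{Jo}. Encoding matrices by systems of subspaces is a familiar device in representation theory, see for example \cite{Br}. Tensor products were used to derandomize Euclidean sections in \cite{IS}.

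\section{Background and preliminaries}

We write $|\cdot|$ for the Euclidean norm and $B_2^m$ for its unit ball. The Hilbert--Schmidt and Euclidean operator norms are $\|\cdot\|_{S_2}$ and $\|\cdot\|_{S_\infty}$. A \emph{contraction} is a matrix $W$ with $\|W\|_{S_\infty}\le1$. The letter $C$ denotes a universal constant whose value may change from line to line. We use the inequality $\|AMB\|_{S_1}\le\|A\|_{S_\infty}\|M\|_{S_1}\|B\|_{S_\infty}$ freely, and also Weyl's inequality, by which the moduli of the eigenvalues of $M$ sum to at most $\|M\|_{S_1}$.

The unit ball of $X_{n,r}$ contains that of $\ell_1^n$ and is contained in $B_2^n$. Hence
\begin{equation}\label{opnorm}
\|T\|_{S_\infty}\le\sqrt n\,\|T\| .
\end{equation}

\begin{lemma}\label{khin}
Let $q$ be even, and let $\varepsilon=(\varepsilon_u)$ be a vector of uniform random signs, any $q$ or fewer of which are independent. Then for every matrix $M$,
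\[
\big(\E|M\varepsilon|^q\big)^{1/q}\le\sqrt q\,\|M\|_{S_2}.
\]
\end{lemma}

\begin{proof}
If $M$ has a single row, expand the $q$th power. The expectation is the same as for independent signs, so it is at most the Gaussian moment $(q-1)!!\,\|M\|_{S_2}^q$. In general, apply the triangle inequality in $L_{q/2}$ to the sum of the squares of the coordinates of $M\varepsilon$.
\end{proof}

The next lemma is a quantitative form of the fact that only scalars commute with $U_1,U_2,U_3$.

\begin{lemma}\label{commutant}
Let $M$ be a $k\times k$ matrix with $\|MU_a-U_aM\|_{S_1}\le\eta$ for $a=1,2,3$, and let $\ell=\lceil\log_2k\rceil$. Then
\[
\big\|M-k^{-1}(\tr M)I\big\|_{S_1}\le4\ell^2\eta .
\]
\end{lemma}

\begin{proof}
If $V$ is a word of length at most $w$ in the matrices $U_a^{\pm1}$, then $\|VMV^{T}-M\|_{S_1}\le w\eta$. So it suffices to express $k^{-1}(\tr M)I$ as an average of matrices $VMV^T$ over words of length at most $4\ell^2$.

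For $0\le j<\ell$, the matrix $U_2^{-j}U_3U_2^{j}$ is diagonal, and it multiplies $e_s$ by $1$ or $-1$ according as the $(j+1)$st binary digit of $s/k$ is $0$ or $1$. Since $k\le2^\ell$, the first $\ell$ digits determine $s$. Averaging over the products of all subsets of these $\ell$ matrices therefore replaces $M$ by its diagonal part. Each product has length at most $\sum_{j<\ell}(2j+1)=\ell^2$.

A further average over $U_1^s$, $0\le s<k$, replaces the diagonal part by $k^{-1}(\tr M)I$. If $s=\sum_{j<\ell}s_j2^j$ in binary, then the identity $U_2U_1U_2^{-1}=U_1^2$ gives
\[
U_1^s=U_1^{s_0}U_2U_1^{s_1}U_2\cdots U_1^{s_{\ell-1}}U_2^{-(\ell-1)},
\]
a word of length at most $3\ell$.
\end{proof}

The only deep result that we need is the following.

\begin{theorem}[Deligne {\cite[Th\'eor\`eme 8.4]{De}}]\label{deligne}
Let $Q$ be a polynomial of degree $e$ in $r$ variables over a finite field $\F$, and let $\psi$ be a nontrivial additive character of $\F$. Suppose that $e$ is prime to the characteristic and that the homogeneous part of $Q$ of degree $e$ defines a smooth projective hypersurface. Then
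\[
\Big|\sum_{\xi\in\F^r}\psi(Q(\xi))\Big|\le(e-1)^r|\F|^{r/2}.
\]
\end{theorem}

\section{Main proof}

The properties of the clouds that we use are collected in the following lemma, whose proof occupies Section \ref{sec:clouds}.

\begin{lemma}\label{key}
Let $q,d,q',d'$ be positive even integers, and let $x$ be uniformly distributed on $\cC(q,d)$.
\begin{enumerate}
\item[(i)] $\E\,xx^T=m^{-1}I$.
\item[(ii)] For every nonempty finite family $\mathcal B$ of vectors in $B_2^m$,
\[
\E\max_{y\in\mathcal B}|\langle x,y\rangle|\le2\sqrt d\,|\mathcal B|^{1/d}m^{-1/2}.
\]
\item[(iii)] If $q\ge r^2(q'+2)$, then for every $m\times m$ contraction $W$,
\[
\E\max_{y\in\cC(q',d')}|\langle Wx,y\rangle|\le2(r+1)\big(q(q'+2d')\big)^{r/2}m^{-1/4+3/(2r)}.
\]
\end{enumerate}
\end{lemma}

Let $\Pi_i$ be the orthogonal projection onto $E_i^\perp$, with $E_i$ as in (\ref{Ei}).

\begin{lemma}\label{invariant}
For every linear map $T$ on $X_{n,r}$ and every $1\le i\le14$,
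\[
\|\Pi_iTJ_i\|_{S_1}\le r^{Cr}m^{2/3+3/(2r)}\|T\| .
\]
\end{lemma}

\begin{proof}
By polar decomposition there is a contraction $W:\R^k\to\R^n$, with range in $E_i^\perp$, such that $\tr(W^TTJ_i)=\|\Pi_iTJ_i\|_{S_1}$. Let $x$ be uniform on $\cC_i$ and put $f=WRx$. By Lemma \ref{key}(i) and the identity $RR^T=I$,
\[
\E\langle f,TJ_iRx\rangle=m^{-1}\|\Pi_iTJ_i\|_{S_1}.
\]
The vector $\rho_iJ_iRx$ belongs to the unit ball of $X_{n,r}$, so
\begin{equation}\label{test}
\|\Pi_iTJ_i\|_{S_1}\le m\rho_i^{-1}\|T\|\;\E\|f\|_*,
\end{equation}
where $\|\cdot\|_*$ is the dual norm. By the definition of the unit ball,
\[
\|f\|_*\le\|f\|_\infty+\sum_{j=1}^{14}\rho_jA_j,\qquad
A_j=\max_{y\in\cC_j}|\langle f,J_jRy\rangle| .
\]
We estimate these terms separately. All the numbers $q_\kappa$ and $d_l$ are at most $r^{33}$. There are three cases, and they cover every $j$ because $\kappa_j<\kappa_i$ implies $l_j<l_i$.

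In Case 1, $\kappa_j=\kappa_i$ and $l_j\ge l_i$. The range of $J_j$ lies in $E_i$, so $A_j=0$.

In Case 2, $l_j<l_i$. The size of $\cC_j$ is at most $m^{2d_{l_j}}\le m^{d_{l_i}/r}$. Apply Lemma \ref{key}(ii) to the vectors $R^TW^TJ_jRy$, $y\in\cC_j$, which lie in $B_2^m$. Since $\rho_j\le1\le m^{1/6}\rho_i$, we obtain
\[
\rho_j\,\E A_j\le r^{C}m^{-1/2+1/r}\le\rho_i\,r^{C}m^{-1/3+1/r}.
\]
The same bound holds for $\E\|f\|_\infty$, by the same argument applied to the $n\le10m\le m^{d_{l_i}/r}$ vectors $R^TW^Te_s$.

In Case 3, $\kappa_j>\kappa_i$. Then $q_{\kappa_i}\ge r^2(q_{\kappa_j}+2)$ and $\rho_j\le m^{-1/12}\rho_i$. Lemma \ref{key}(iii), applied to the contraction $R^TJ_j^TWR$, gives
\[
\rho_j\,\E A_j\le\rho_j\,r^{Cr}m^{-1/4+3/(2r)}\le\rho_i\,r^{Cr}m^{-1/3+3/(2r)}.
\]

Thus $\E\|f\|_*\le\rho_i\,r^{Cr}m^{-1/3+3/(2r)}$, and the lemma follows from (\ref{test}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
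Put
\[
\delta=\|T\|_{S_\infty}+\max_i\|\Pi_iTJ_i\|_{S_1}.
\]
By (\ref{opnorm}), Lemma \ref{invariant} and the bound $m\le2^rn$,
\begin{equation}\label{delta}
\delta\le r^{Cr}n^{2/3+3/(2r)}\|T\| .
\end{equation}
Let $T_{ab}=I_a^TTI_b$ for $1\le a,b\le6$. The subspace $E_b$ is spanned by the summands numbered $b,\dots,6$, so $\|T_{ab}\|_{S_1}\le\delta$ when $a<b$. The subspace $E_{13-b}$ is spanned by the summands numbered $1,\dots,b$, and $J_{13-b}=I_b$, so the same bound holds when $a>b$. The last $n-6k\le11$ rows and columns of $T$ contribute at most $22\|T\|_{S_\infty}$ to the norm $\|\cdot\|_{S_1}$. Therefore the block diagonal matrix $D=\sum_{a=1}^6I_aT_{aa}I_a^T$ satisfies
\begin{equation}\label{block}
\|T-D\|_{S_1}\le52\delta .
\end{equation}
Write $\Pi=\Pi_{13}=\Pi_{14}$. By (\ref{block}), both $\|\Pi DJ_{13}\|_{S_1}$ and $\|\Pi DJ_{14}\|_{S_1}$ are at most $53\delta$.

Set $U_0=I$, and for $3\le a\le6$ define
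\[
N_a=I_a^T-I_1^T-U_{a-3}I_2^T .
\]
Then $N_aJ_{13}=N_aJ_{14}=0$, so $N_a=N_a\Pi$. Also $\|N_a\|_{S_\infty}=\sqrt3$, and
\[
\sqrt5\,N_aDJ_{13}=T_{aa}-T_{11},\qquad
\sqrt5\,N_aDJ_{14}=T_{aa}U_{a-3}-U_{a-3}T_{22}.
\]
Both right hand sides thus have $S_1$ norm at most $C\delta$. The first identity for $3\le a\le 6$ and the second for $a=3$ give
\[
\|T_{aa}-T_{11}\|_{S_1}\le C\delta\qquad(1\le a\le6).
\]
The second identity for $a=4,5,6$ then gives $\|T_{11}U_b-U_bT_{11}\|_{S_1}\le C\delta$ for $b=1,2,3$.

Let $t=k^{-1}\tr T_{11}$, and note that $|t|\le\delta$. Lemma \ref{commutant} and (\ref{block}) yield
\[
\|T-tI\|_{S_1}\le52\delta+\sum_{a=1}^6\|T_{aa}-tI\|_{S_1}+11|t|\le C(\log n)^2\delta .
\]
Since $\log n\le4rn^{1/(4r)}$, the theorem follows from (\ref{delta}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Theorem \ref{main} says that $\|T\|\ge\lambda n^{-1}\|T-tI\|_{S_1}$ for some real $t$. If $P$ is a projection of rank $j$, Weyl's inequality gives
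\[
\|P-tI\|_{S_1}\ge j|1-t|+(n-j)|t|\ge\min\{j,n-j\},
\]
which proves (i). Every basis has a partial sum projection of rank $\lfloor n/2\rfloor$, which proves (ii). If $S^2=-I$, then every eigenvalue of $S-tI$ has modulus at least $1$, so $\|S-tI\|_{S_1}\ge n$. This proves (iii).
\end{proof}

\section{Analysis of the point clouds}\label{sec:clouds}

Identify $\R^m$ with the $r$th tensor power of $\R^p$ through $\xi\mapsto(\xi_1,\dots,\xi_r)$. A uniformly distributed member of $\cC(q,d)$ can then be written as
\begin{equation}\label{product}
x=\Delta_g(a_1\otimes\dots\otimes a_r),\qquad a_j(u)=p^{-1/2}\psi(f_j(u)),
\end{equation}
where $\Delta_g$ is the diagonal matrix with entries $\psi(\Tr g(\xi))$, and $g,a_1,\dots,a_r$ are independent. By polynomial interpolation, the coordinates of $\sqrt p\,a_j$ are uniform signs, any $q$ or fewer of which are independent. The $m^q$ members of the cloud that share the same $g$ will be called a \emph{cluster}.

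We first bound the marginals of the cloud. The next lemma says that the $\ell_d$ norm of the sequence $(\langle x,y\rangle)_{x\in\cC(q,d)}$ obeys a Gaussian bound in every direction $y$.

\begin{lemma}\label{marginals}
For every $y\in B_2^m$,
\[
\big(\E|\langle x,y\rangle|^d\big)^{1/d}\le2\sqrt{d/m}.
\]
\end{lemma}

\begin{proof}
Condition on $a_1,\dots,a_r$. We have
\[
g(\xi)=\xi^{q+1}\sum_{s=1}^d\gamma_s(\xi^2)^{s-1},
\]
and squaring is injective on $\K$. By interpolation, the values of $g$ at any $d$ or fewer distinct nonzero points are independent and uniform on $\K$. Since $\psi\circ\Tr$ is a nontrivial character, the signs $\sqrt m\,x(\xi)$, $\xi\ne0$, satisfy the hypothesis of Lemma \ref{khin} with exponent $d$. They contribute at most $\sqrt{d/m}$. The coordinate $\xi=0$ contributes at most $m^{-1/2}$.
\end{proof}

The remaining lemmas concern a second cloud $\cC'=\cC(q',d')$. Put
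\[
\mu=(q'+2d')^rm^{-1/2},\qquad\tau=\sqrt{2\mu}.
\]

\begin{lemma}\label{coherence}
If $y,y'\in\cC'$ lie in different clusters, then $|\langle y,y'\rangle|\le\mu$.
\end{lemma}

\begin{proof}
Let $(f_j),g$ and $(f_j'),g'$ be the polynomials that define $y$ and $y'$ in (\ref{cloud}). Then $m\langle y,y'\rangle=\sum_{\xi\in\F^r}\psi(Q(\xi))$, where
\[
Q(\xi)=\sum_{j=1}^r(f_j-f_j')(\xi_j)+\Tr\big((g-g')(\xi)\big).
\]
The leading term of $g-g'$ is $\gamma\xi^e$, with $\gamma\ne0$, $e$ odd and $q'<e<q'+2d'$.

Let $\omega_1,\dots,\omega_r$ be the chosen basis of $\K$ over $\F$. For each $\sigma$ in the Galois group of $\K/\F$, consider the linear form $L_\sigma=\sum_j\sigma(\omega_j)\xi_j$. These $r$ forms are linearly independent, because the extension is separable. For $\beta\in\K$ and $h\ge1$ we have
\[
\Tr(\beta\xi^h)=\sum_\sigma\sigma(\beta)L_\sigma^h .
\]
The right side is a form of degree $h$ in $\xi_1,\dots,\xi_r$, and its coefficients lie in $\F$ since they are Galois invariant. So $Q$ is a polynomial of degree $e$ over $\F$ with top homogeneous part $\sum_\sigma\sigma(\gamma)L_\sigma^e$. In the coordinates $L_\sigma$, the partial derivatives of this form are $e\sigma(\gamma)L_\sigma^{e-1}$. As $e$ is odd, their only common zero over the algebraic closure is the origin. Theorem \ref{deligne} therefore applies and gives $m|\langle y,y'\rangle|\le(e-1)^r\sqrt m$.
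\end{proof}

\begin{lemma}\label{list}
For every $v\in B_2^m$, at most $m^{q'+1}$ members $y$ of $\cC'$ satisfy $|\langle v,y\rangle|\ge\tau$.
\end{lemma}

\begin{proof}
Suppose that $y_1,\dots,y_N$ satisfy the inequality and lie in different clusters. For a suitable choice of signs, Lemma \ref{coherence} gives
\[
2\mu N^2=(N\tau)^2\le\Big|\sum_{s=1}^N\pm y_s\Big|^2\le N+\mu N^2 .
\]
Hence $N\le1/\mu\le m$. Each cluster has $m^{q'}$ members.
\end{proof}

We can now compare a random tensor product with the whole of $\cC'$. The point of the next estimate is that $d'$, which controls the size of $\cC'$, does not appear in the exponent of $m$.

\begin{lemma}\label{tensor}
Let $a_1,\dots,a_r$ be as in (\ref{product}), let $W$ be an $m\times m$ contraction, and put $K=\sqrt q\,m^{(q'+2)/q}$. Then
\[
\E\max_{y\in\cC'}|\langle W(a_1\otimes\dots\otimes a_r),y\rangle|\le(r+1)K^r\sqrt p\,\tau .
\]
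\end{lemma}

\begin{proof}
For $0\le j\le r$ and $y\in\cC'$ define
\[
z_j(y)=\Big(p^{-j}\sum_{u\in\F^j}\big\langle W(e_u\otimes a_{j+1}\otimes\dots\otimes a_r),y\big\rangle^2\Big)^{1/2},
\qquad Z_j=\max_{y\in\cC'}z_j(y),
\]
where $(e_u)$ is the standard basis of the $j$th tensor power of $\R^p$. These quantities depend only on $a_{j+1},\dots,a_r$. We wish to bound $\E Z_0$, and we know that
\[
Z_r=m^{-1/2}\max_{y\in\cC'}|W^Ty|\le m^{-1/2}\le\tau .
\]

Fix $j\ge1$ and condition on $a_{j+1},\dots,a_r$. Write $\E_j$ for the expectation over $a_j$. Let $M_y$ be the matrix with entries
\[
p^{-(j-1)/2}\big\langle W(e_u\otimes e_w\otimes a_{j+1}\otimes\dots\otimes a_r),y\big\rangle,
\qquad u\in\F^{j-1},\ w\in\F .
\]
Then $z_{j-1}(y)=|M_ya_j|$ and $\|M_y\|_{S_2}=\sqrt p\,z_j(y)$. From $|a_j|=1$ and from Lemma \ref{khin} respectively, we obtain
\begin{equation}\label{step}
z_{j-1}(y)\le\sqrt p\,z_j(y),\qquad
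\big(\E_j\,z_{j-1}(y)^q\big)^{1/q}\le\sqrt q\,z_j(y).
\end{equation}

Consider the list $\Lambda=\{y\in\cC':z_j(y)\ge\tau\}$, which does not depend on $a_j$. Each $y\in\Lambda$ has inner product at least $\tau$ in absolute value with one of the $p^j\le m$ vectors $W(e_u\otimes a_{j+1}\otimes\dots\otimes a_r)$, $u\in\F^j$. These vectors lie in $B_2^m$, so Lemma \ref{list} gives $|\Lambda|\le m^{q'+2}$.

Use the first bound in (\ref{step}) outside $\Lambda$ and the second one on $\Lambda$. By Jensen's inequality,
\[
\E_jZ_{j-1}\le\sqrt p\,\tau+\Big(\sum_{y\in\Lambda}\E_j\,z_{j-1}(y)^q\Big)^{1/q}\le\sqrt p\,\tau+KZ_j .
\]
Hence $\E Z_{j-1}\le\sqrt p\,\tau+K\,\E Z_j$ for $1\le j\le r$. Since $K\ge1$, iteration gives
\[
\E Z_0\le\sqrt p\,\tau(1+K+\dots+K^{r-1})+K^r\tau\le(r+1)K^r\sqrt p\,\tau .
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
For (i), note that $q\ge2$ gives $\E\,a_ja_j^T=p^{-1}I$. By independence, $a_1\otimes\dots\otimes a_r$ has second moment matrix $m^{-1}I$, and conjugation by $\Delta_g$ leaves this unchanged.

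For (ii), Jensen's inequality and Lemma \ref{marginals} give
\[
\E\max_{y\in\mathcal B}|\langle x,y\rangle|\le\Big(\sum_{y\in\mathcal B}\E|\langle x,y\rangle|^d\Big)^{1/d}\le2\sqrt d\,|\mathcal B|^{1/d}m^{-1/2}.
\]

For (iii), condition on $g$ and apply Lemma \ref{tensor} to the contraction $W\Delta_g$. The assumption $q\ge r^2(q'+2)$ gives $K^r\le q^{r/2}m^{1/r}$. Finally, $\sqrt p=m^{1/(2r)}$ and $\tau=\sqrt2\,(q'+2d')^{r/2}m^{-1/4}$.
\end{proof}

\end{document}
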